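\documentclass[11pt, letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}

\title[Entropy and the Weyl remainder]{An entropy bound for the Weyl remainder on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed manifold without conjugate points, we bound the constant in Bérard's remainder for the Weyl law by the entropy of the Liouville measure. It follows that this constant is controlled by the volume and the total scalar curvature alone.
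\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a smooth, closed, connected Riemannian manifold of dimension $n\geq 2$. We write $0=\lambda_0^2<\lambda_1^2\leq\dots$ for the eigenvalues of $-\Delta$, and we set
\begin{equation*}
N(\lambda):=\#\{\lambda_j\leq\lambda\},\qquad c_M:=\frac{n\vol(B^\ast M)}{(2\pi)^n},\qquad R(\lambda):=N(\lambda)-\frac{c_M}{n}\lambda^n .
\end{equation*}
The next estimate is due to Bérard for surfaces and in non-positive curvature, and to Bonthonneau in general.

\begin{theorem}[\cite{Ber77,Bon17}]\label{thm:old}
If $M$ has no conjugate points, then $R(\lambda)=\bigO(\lambda^{n-1}/\log\lambda)$.
\end{theorem}

Let $\varphi_t$ be the geodesic flow on $SM$, and $\mu$ the Liouville probability measure. For $\mu$-almost every $v$, let $m(v)\leq n-1$ be the number of positive Lyapunov exponents of $v$, and $\chi(v)$ their sum, both counted with multiplicity. Our main result is

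\begin{theorem}\label{thm:new}
If $M$ has no conjugate points, then
\begin{equation}\label{eq:main}
\limsup_{\lambda\to\infty}\frac{\log\lambda}{\lambda^{n-1}}\,|R(\lambda)|\ \leq\ \pi c_M\int_{SM}\frac{\chi}{n-1+m}\,d\mu .
\end{equation}
\end{theorem}

By Pesin's formula, $\int\chi\,d\mu$ is the metric entropy $h_\mu$. So the right-hand side is at most $\pi c_Mh_\mu/(n-1)$, and it equals half of this when the flow is Anosov. One can also remove the dynamics from the statement.

\begin{theorem}\label{thm:curv}
Assume that $M$ has no conjugate points, and let $\overline{S}\leq0$ be the mean value of its scalar curvature. Then
\begin{equation*}
\limsup_{\lambda\to\infty}\frac{\log\lambda}{\lambda^{n-1}}\,|R(\lambda)|\ \leq\ \frac{\pi}{2}\,c_M\sqrt{\frac{-\overline{S}}{n(n-1)}} .
\end{equation*}
For a surface of area $A$ and Euler characteristic $\mathrm{e}(M)$, the bound is $\frac14\sqrt{2\pi|\mathrm{e}(M)|A}$.
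\end{theorem}

The constant given by the proof of theorem \ref{thm:old} comes from the worst growth rate of the Hadamard coefficients, over all geodesics. In theorem \ref{thm:new} only \emph{typical} geodesics matter, and theorem \ref{thm:curv} involves no pointwise bound on the curvature at all.

Remainders of Bérard's order were obtained under dynamical hypotheses by Volovoy \cite{Vol90} and Canzani--Galkowski \cite{CG23}, and off the diagonal by Keeler \cite{Kee19}. The closest earlier result is that of Savale \cite{Sav23}. In negative curvature, he bounds the left-hand side of \eqref{eq:main} by $4c_M\Lambda_{\max}$ and by $16c_Mh_{\mathrm{top}}/(2n-1)$, where $\Lambda_{\max}$ is the maximal expansion rate and $h_{\mathrm{top}}$ the topological entropy. Since $h_\mu\leq h_{\mathrm{top}}\leq(n-1)\Lambda_{\max}$, our constant is smaller than both by a factor of at least $8/\pi$. It also requires no hyperbolicity, no ergodicity and no sign of the curvature.

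To describe the proof, let us put
\begin{equation*}
L:=\log\lambda,\qquad D:=\sqrt{-\Delta}-\lambda,\qquad \tr X:=\frac{L}{c_M\lambda^{n-1}}\Tr X .
\end{equation*}
We say that $g$ is \emph{of type $\kappa$} if it is a Schwartz function and $\hat g(t)=\int g(s)e^{-its}ds$ is supported in $[-\kappa,\kappa]$. Then $g(LD)$ involves the wave group for $|t|\leq\kappa L$. To a Borel set $E\subset SM$ we attach a semiclassical operator $Q(E)$, whose symbol is the indicator function of $E$ smoothed at a scale $\lambda^{-\delta}$ (see section \ref{sec:short}). What Bérard's method gives is the following.

\begin{lemma}\label{lemma:old}
If $M$ has no conjugate points, there is $c_0>0$ such that for $g$ of type $c_0$, uniformly in $E$,
\begin{equation}\label{eq:trace}
\tr\big(g(LD)Q(E)\big)=\mu(E)\int g+o(1)\qquad(\lambda\to\infty).
\end{equation}
\end{lemma}

Theorem \ref{thm:new} will follow from

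\begin{lemma}\label{lemma:new}
Assume that $M$ has no conjugate points. Let $\kappa>0$, and let $E$ be a fixed Borel set on which $\kappa\chi<n-1+m$ almost everywhere. Then \eqref{eq:trace} holds for every $g$ of type $\kappa$.
\end{lemma}

There are two obstacles. First, we have no useful parametrix for such times along an arbitrary geodesic, since a wave front may expand and then contract again. We will see that this does not happen along typical geodesics. Second, Oseledets' theorem gives no rate of decay for the measure of the other geodesics. We discard them inside a spectral window of width $1/L$, where lemma \ref{lemma:old} makes a rate unnecessary.

\begin{remark}
One would like to have $R(\lambda)=o(\lambda^{n-1}/\log\lambda)$ on every manifold without conjugate points, and we do not prove this. Theorem \ref{thm:new} gives it only if $h_\mu=0$, and we know of no non-flat example of this situation. In constant negative curvature, \eqref{eq:main} is the bound given by Selberg's trace formula when no cancellation between closed geodesics is used; see \cite{Sar02} for an arithmetic refinement. For Anosov surfaces, lemma \ref{lemma:new} stops at the time $2L/h_\mu$. This is the time at which a quantized hyperbolic toral automorphism can return to a scalar \cite{BDB00}, which suggests that the linearized flow alone cannot take one further. We do not claim that \eqref{eq:main} is attained when $h_\mu>0$.
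\end{remark}

\section{Proof}

From now on $M$ has no conjugate points. Several ideas below are borrowed. Propagating WKB states for long logarithmic times between phase space cutoffs goes back to Anantharaman \cite{Ana08}, and Ehrenfest times depending on the trajectory were used by Rivière \cite{Riv10}. Extremal band-limited functions serve as in the bounds for the argument of the zeta function \cite{CCM13}. Theorem \ref{thm:curv} is deduced by the arguments of Green \cite{Gre58} and Freire--Mañé \cite{FM82}.

Along the geodesic of $v\in SM$, we write orthogonal Jacobi fields in a parallel frame, so that $J''+\mathbb{K}J=0$. The linearized flow
\begin{equation*}
\Phi_t=\Phi_t(v):(J(0),J'(0))\longmapsto(J(t),J'(t))
\end{equation*}
is symplectic, and $\|\Phi_t\|\leq e^{C|t|}$. Let $\mathbb{A}$ and $\mathbb{D}_t$ be the matrix solutions with $\mathbb{A}(0)=0$, $\mathbb{A}'(0)=I$ and $\mathbb{D}_t(0)=I$, $\mathbb{D}_t(t)=0$. Put $\mathbb{U}=\mathbb{A}'\mathbb{A}^{-1}$. For each $r_0>0$, uniformly in $v$,
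\begin{equation}\label{eq:Bon}
\|\mathbb{A}(t)^{-1}\|+\|\mathbb{U}(t)\|+\|\mathbb{D}_t'(0)\|\leq C\qquad(t\geq r_0).
\end{equation}
The bound on the first term is the main estimate of \cite{Bon17}. The other two matrices are symmetric and are bounded by Riccati comparison \cite[lemma 2.8]{Ebe73}, since $-\mathbb{D}_t'(0)$ is the matrix $\mathbb{U}(t)$ of the reversed geodesic. Every Jacobi field satisfies
\begin{equation}\label{eq:two-point}
J'(0)=\mathbb{D}_t'(0)J(0)+\mathbb{A}(t)^{-1}J(t).
\end{equation}
Let $\Gamma$ be the deck group of the universal cover $\widetilde{M}$. For $y=\exp_x(rv)$ in $\widetilde{M}$, put $\vartheta(x,y)=\det\mathbb{A}(r)$. This is the volume density in polar coordinates around $x$, and $\partial_r\log\vartheta=\Delta_y d(x,y)$.

\begin{proof}[Proof of theorem \ref{thm:curv}, assuming theorem \ref{thm:new}]
Green's limit $\mathbb{V}(v)=\lim_{t\to+\infty}\mathbb{D}_t'(0)$ is bounded, measurable and symmetric, and it solves $\mathbb{V}'+\mathbb{V}^2+\mathbb{K}=0$ along the flow. Integrating the trace of this equation gives $\int\Tr\mathbb{V}^2\,d\mu=-\overline{S}/n$, as in \cite{Gre58}.

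For almost every $v$, the exponentially decaying Jacobi fields form a space of dimension $m$. By \eqref{eq:Bon} and \eqref{eq:two-point}, they satisfy $J'=\mathbb{V}J$ at all times. So the $m$-volume spanned by a basis $J_1(t),\dots,J_m(t)$ is $e^{-\chi t+o(t)}$. Its logarithmic derivative is the trace of $\mathbb{V}$ on an $m$-plane, which is at most $(m\Tr\mathbb{V}^2)^{1/2}$ in absolute value. As $n-1+m\geq2\sqrt{m(n-1)}$, we get
\begin{equation*}
\frac{\chi}{n-1+m}\leq\frac{1}{2\sqrt{n-1}}\lim_{t\to\infty}\frac1t\int_0^t\big(\Tr\mathbb{V}(\varphi_sv)^2\big)^{1/2}ds .
\end{equation*}
It remains to integrate in $v$, using Birkhoff's theorem and the Cauchy--Schwarz inequality. For surfaces, apply the Gauss--Bonnet formula.
\end{proof}

\subsection{Short times}\label{sec:short}

Fix $\beta\in C_c^\infty((-1,1);[0,1])$ equal to $1$ near $0$, and a small $\delta\in(0,1/10)$. With the Sasaki distance on $SM\simeq S^\ast M$, let
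\begin{equation*}
q_E(v)=\frac{\int_E\beta(\lambda^{2\delta}d(v,v')^2)\,d\mu(v')}{\int_{SM}\beta(\lambda^{2\delta}d(v,v')^2)\,d\mu(v')} .
\end{equation*}
This function takes values in $[0,1]$ and is supported within $\lambda^{-\delta}$ of $E$. Uniformly in $E$, it satisfies $\nabla^lq_E=\bigO(\lambda^{l\delta})$ and $\int q_E\,d\mu=\mu(E)+o(1)$. We let $Q(E)$ be the left quantization of $\beta(2|\xi|-2)\,q_E(x,\xi/|\xi|)$ with parameter $h=1/\lambda$, in a fixed finite atlas of small charts.

The operator $Q=Q(E)$ is additive in $E$. By the calculus of $S_\delta$ symbols and Gårding's inequality \cite[chapters 4 and 14]{Zwo12}, it is uniformly bounded on semiclassical Sobolev spaces, and on $L^2$ we have
\begin{equation}\label{eq:Garding}
\|Q-Q^\ast\|=o(1),\qquad 0\leq QQ^\ast\leq\Re Q+o(1),\qquad \|Q(SM)-\beta(2D/\lambda)\|=o(1).
\end{equation}

We need two known facts. Let $\rho$ be an even Schwartz function such that $\hat\rho$ has small support and equals $1$ near $0$. The first fact is that
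\begin{equation}\label{eq:DG}
\begin{gathered}
(N\ast\rho)(\lambda)=\frac{c_M}{n}\lambda^n+\bigO(\lambda^{n-2}L),\\
\Tr\big(\rho(D-s)Q(E)\big)=c_M\lambda^{n-1}(\mu(E)+o(1)),
\end{gathered}
\end{equation}
uniformly in $E$ and $|s|\leq1$. The first line is in \cite{DG75}. The second is the usual stationary phase computation \cite[chapter 10]{DS99}; for $S_\delta$ symbols see \cite[section 3.1]{Sav23}.

The second fact is Bérard's estimate. Fix $t_0>0$. If $\theta$ is supported in $\{t_0\leq|t|\leq T\}$, and is bounded together with each of its derivatives independently of $T$ and $\lambda$, then
\begin{equation}\label{eq:Berard}
\sup_{x,y\in M}\Big|\int\theta(t)e^{itD}(x,y)\,dt\Big|\leq C'\lambda^{(n-1)/2}e^{CT},
\end{equation}
where $C$ depends only on $M$. This comes from the Hadamard parametrix \cite{Ber77,HT15}, whose coefficients are bounded in our setting in \cite{Bon17}; see also \cite{Kee19}.

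\begin{proof}[Proof of lemma \ref{lemma:old}]
Write
\begin{equation*}
g(LD)=\frac1L\int g(s)\rho(D-s/L)\,ds+\frac{1}{2\pi L}\int\hat g(t/L)(1-\hat\rho(t))e^{itD}dt .
\end{equation*}
By \eqref{eq:DG}, the first term gives the right-hand side of \eqref{eq:trace}. Here the range $|s|>L$ is negligible, because $N(u+1)-N(u)=\bigO(1+|u|^{n-1})$. The kernel of $Q(E)$ has $L^1$ norm $\bigO(\lambda^{n\delta})$. So by \eqref{eq:Berard}, the second term contributes $\bigO(\lambda^{-(n-1)/2+Cc_0+n\delta})$. We fix $c_0$ and $\delta$ so that $Cc_0+n\delta<1/4$.
\end{proof}

Suppose in addition that $g$ is real and even with $\int g=1$, and let $F(s)=\int_s^\infty g$. The same splitting applies to $F(LD)$. The first term has trace $\int g(s)(N\ast\rho)(\lambda+s/L)\,ds$. The second is covered by \eqref{eq:Berard} with $\theta(t)=\hat g(t/L)(1-\hat\rho(t))/t$. Hence $\Tr F(LD)=c_M\lambda^n/n+o(\lambda^{n-1}/L)$, which means that
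\begin{equation}\label{eq:R}
\frac{L\,R(\lambda)}{c_M\lambda^{n-1}}=\tr f_0(LD)+o(1),\qquad f_0:=\mathbf{1}_{(-\infty,0]}-F .
\end{equation}

Let us record some estimates in the norm $\|X\|_1:=\tr|X|$, for a bounded, rapidly decreasing Borel function $f$. By theorem \ref{thm:old},
\begin{equation}\label{eq:count}
\|\mathbf{1}_{[s,s+1]}(LD)\|_1\leq C(1+|s|)^n .
\end{equation}
Thus $\|f(LD)\|_1=\bigO(1)$, and the contribution of $|LD|>S$ tends to $0$ as $S\to\infty$, uniformly in $\lambda$. Given $c>0$, pick $g_c\geq\mathbf{1}_{[0,1]}$ of type $c$. Then
\begin{equation}\label{eq:majorant}
f^\sharp:=\sum_{k\in\mathbb{Z}}\Big(\sup_{[k,k+1]}|f|\Big)g_c(\cdot-k)
\end{equation}
is a majorant of $|f|$ of type $c$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\|f(LD)Q\|_1^2\leq\|f(LD)\|_1\,\tr\big(f^\sharp(LD)QQ^\ast\big).
\end{equation*}
Take $c=c_0$, and use \eqref{eq:Garding} and lemma \ref{lemma:old}. We obtain, uniformly in $E$,
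\begin{equation}\label{eq:discard}
\|f(LD)Q(E)\|_1\leq C_f\sqrt{\mu(E)}+o(1),\qquad\|f(LD)(1-Q(SM))\|_1=o(1).
\end{equation}

\subsection{Beurling's method}

Here we deduce theorem \ref{thm:new} from lemma \ref{lemma:new}. Let $\omega=\chi/(n-1+m)$, which is a bounded function, and let $\eta>0$. Up to a null set, $SM$ is the union of finitely many sets
\begin{equation*}
E_i=\{(i-1)\eta\leq\omega<i\eta\},\qquad i\geq1 .
\end{equation*}
Lemma \ref{lemma:new} applies to $E_i$ with $\kappa_i=1/(i\eta)$. In \eqref{eq:R}, choose $F'$ of type $c$, where $c\leq c_0$ and $c<\min\kappa_i$. Note that $\int f_0=0$.

We claim that there is $g_i\geq f_0$ of type $\kappa_i$ with $\int g_i\leq\pi/\kappa_i+\eta$. Beurling's function $B$ is entire of exponential type $2\pi$, and satisfies $B\geq\sgn$ on $\mathbb{R}$ and $\int(B-\sgn)=1$; see \cite{Vaa85}. For $c<\kappa'<\kappa_i$, the function
\begin{equation*}
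G(s)=\tfrac12\big(1+B(-\kappa's/2\pi)\big)-F(s)
\end{equation*}
is therefore an integrable majorant of $f_0$, with $\supp\hat G\subset[-\kappa',\kappa']$ and $\int G=\pi/\kappa'$. Take $w$ of type $1$ with $0\leq w\leq w(0)=1$, and let $w_a(s)=w(as)$. Then
\begin{equation*}
g_i=w_aG+\big((1-w_a)f_0\big)^\sharp
\end{equation*}
has the required properties, if $\kappa'$ is close to $\kappa_i$ and $a$ is then small enough.

Now $\Re Q(E_i)\geq-o(1)$ by \eqref{eq:Garding}. So \eqref{eq:discard} and lemma \ref{lemma:new} give
\begin{align*}
\tr f_0(LD)&=\sum_i\Re\tr\big(f_0(LD)Q(E_i)\big)+o(1)\\
&\leq\sum_i\Re\tr\big(g_i(LD)Q(E_i)\big)+o(1)\ \leq\ \pi\int\omega\,d\mu+(\pi+1)\eta+o(1).
\end{align*}
Since $-f_0(s)\leq f_0(-s)\leq g_i(-s)$, the same bound holds for $-\tr f_0(LD)$. By \eqref{eq:R}, letting $\eta\to0$ proves \eqref{eq:main}.

\subsection{Regular geodesics}

We turn to lemma \ref{lemma:new}, and we may assume $\kappa>c_0$. Up to a null set, $E$ is a countable disjoint union of sets with the following property:
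\begin{equation}\label{eq:E}
\begin{gathered}
\text{$m$ is constant, $\chi<\chi_0$, and all positive exponents exceed $\sigma$,}\\
\text{where $\sigma>0$ and $\chi_0>0$ are constants with $\kappa\chi_0<n-1+m$.}
\end{gathered}
\end{equation}
By additivity and \eqref{eq:discard}, we may assume that $E$ itself satisfies \eqref{eq:E}.

We will cut time into blocks of length $\tau=\eps L$, where $\eps>0$ is small and is chosen last. We write
\begin{equation*}
X\lessapprox Y\quad\text{if}\quad|X|\leq\lambda^{C\eps}Y\ \text{ for }\lambda\geq\lambda_0(\eps),
\end{equation*}
where $C$ is \emph{independent of $\eps$}. It may depend on $M,\kappa,\chi_0,\sigma$ and on the number of derivatives involved. Only a finite number of derivatives, independent of $\eps$, will be used. Powers of $L$ and constants depending on $\eps$ are $\lessapprox1$.

Let $\mathcal{J}_t(v)=\|\wedge^{n-1}\Phi_t(v)\|$. A symplectic matrix has the same singular values as its inverse, so $\mathcal{J}_{-\tau}(v)=\mathcal{J}_\tau(\varphi_{-\tau}v)$. For $q=1,2,3$, let $G_q$ be the set of $v\in SM$ such that
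\begin{equation}\label{eq:good}
|\xi|^2\leq e^{q\eps^2\tau}|\Phi_\tau\xi|\,|\Phi_{-\tau}\xi|\ \text{ for all }\xi,\qquad\mathcal{J}_\tau(v)\leq e^{q\eps^2\tau}\mathcal{J}_{-\tau}(v).
\end{equation}
Let $G^0_q$ be the set of $v$ such that $\mathcal{J}_\tau(v)\leq e^{(\chi_0+q\eps^2)\tau}$ and $\Phi_\tau(v)$ has at least $m$ singular values $\geq e^{(\sigma-q\eps^2)\tau}$.

The first two derivatives of $\varphi_t$ are $\bigO(e^{C|t|})$, and $|\Phi_t\xi|\geq e^{-C|t|}|\xi|$. So for small $\eps$, moving $v$ by $\lambda^{-\delta/2}$ changes $|\Phi_{\pm\tau}\xi|$ by a factor $1+o(1)$. It follows that
\begin{equation}\label{eq:stable}
\text{the $\lambda^{-\delta/2}$-neighbourhoods of $G_q$ and $G_q^0$ lie in $G_{q+1}$ and $G^0_{q+1}$.}
\end{equation}
Our cutoffs will be associated with the sets
\begin{align*}
G'&=\{v:\ \varphi_tv\in G_1\text{ for }|t|\leq3\tau\},\\
E'&=\{v\in E\cap G':\ \varphi_tv\in G^0_1\text{ for }|t|\leq1\}.
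\end{align*}
By Oseledets' theorem \cite{Ose68}, almost every $v$ has a splitting $\xi=\sum\xi_i$ and exponents $\chi_i$ such that, as $\tau\to\infty$,
\begin{equation*}
\log|\Phi_t\xi|=\max_i\big(\chi_it+\log|\xi_i|\big)+o(\tau),
\end{equation*}
uniformly in $\xi\neq0$ and $|t|\leq4\tau$. The maximum is a convex function of $t$. Moreover, for $|t|\leq3\tau$ the singular values of $\Phi_{\pm\tau}(\varphi_tv)$ are $e^{\pm\chi_i\tau+o(\tau)}$, so that $\mathcal{J}_{\pm\tau}(\varphi_tv)=e^{\chi(v)\tau+o(\tau)}$. For large $\lambda$, such a $v$ thus belongs to $G'$, and to $E'$ if $v\in E$. Hence, for fixed $\eps$,
\begin{equation}\label{eq:full}
\mu(SM\setminus G')\to0,\qquad\mu(E\setminus E')\to0 .
\end{equation}

We call a geodesic segment $(\varphi_tv)_{0\leq t\leq r}$ \emph{$q$-regular} if $r\leq2\kappa L$, $v\in G_q^0$, and $\varphi_tv\in G_q$ for all $t\in[0,r]$. A pair $(x,y)$ in $\widetilde{M}$ is $q$-regular if the segment from $x$ to $y$ is.

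\begin{lemma}\label{lemma:regular}
Fix $r_0>0$. Along a $3$-regular segment of length $r$, the following hold.
\begin{enumerate}
\item[(a)] If $J(0)=0$, $0\leq s\leq t\leq r$ and $t\geq r_0$, then $|J(s)|+|J'(s)|\lessapprox|J(t)|$.
\item[(b)] $\det\mathbb{A}(r)\lessapprox e^{\chi_0r}$.
\item[(c)] There is a subspace $\mathcal{F}$ of dimension $m$ such that $|\Phi_s\xi|\lessapprox e^{-\sigma s}|\xi|$ for $\xi\in\mathcal{F}$ and $0\leq s\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lfloor r/\tau\rfloor$, so that $k^2\eps^2\leq4\kappa^2$. For $\xi\neq0$, put $p_j=\log|\Phi_{j\tau}\xi|$. By \eqref{eq:good},
\begin{equation}\label{eq:second-diff}
p_{j+1}-2p_j+p_{j-1}\geq-3\eps^2\tau\qquad(0<j<k).
\end{equation}
So $p_j$ exceeds the affine interpolation of $p_0$ and $p_k$ by at most $\frac32\eps^2\tau j(k-j)=\bigO(\tau)$. As $s\mapsto\log|\Phi_s\xi|$ is uniformly Lipschitz, we deduce
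\begin{equation}\label{eq:convex}
|\Phi_s\xi|\lessapprox|\xi|^{1-s/r}\,|\Phi_r\xi|^{s/r}\qquad(0\leq s\leq r).
\end{equation}

In (a), the Cauchy data of $J$ at times $0$ and $t$ are $(0,\mathbb{A}(t)^{-1}J(t))$ and $(J(t),\mathbb{U}(t)J(t))$. Both are $\bigO(|J(t)|)$ by \eqref{eq:Bon}, and we apply \eqref{eq:convex} to the initial segment of length $t$.

For (b), induction on $j<k$ gives $\mathcal{J}_\tau(\varphi_{j\tau}v)\leq e^{(\chi_0+3(j+1)\eps^2)\tau}$. Since $\mathcal{J}$ is submultiplicative, $\det\mathbb{A}(r)\leq\mathcal{J}_r(v)\leq e^{\chi_0r+\bigO(\tau)}$.

For (c), there is an $m$-dimensional space of vectors $\xi$ for which $p_1-p_0\geq(\sigma-3\eps^2)\tau$. For these, \eqref{eq:second-diff} gives $p_k-p_0\geq\sigma k\tau-\bigO(\tau)$. So $\Phi_r$ has $m$ singular values $\geq e^{\sigma r-\bigO(\tau)}$. Being symplectic, it also has $m$ singular values $\lessapprox e^{-\sigma r}$. Let $\mathcal{F}$ be spanned by the corresponding singular vectors, and apply \eqref{eq:convex}.
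\end{proof}

Property (a) also controls higher derivatives. For $x,y\in\widetilde{M}$ at distance $r>0$, let $c_{x,y}:[0,1]\to\widetilde{M}$ be the geodesic from $x$ to $y$, and let
\begin{equation*}
Z(x,y)=r+\sup_{0<s\leq t\leq r}\|\mathbb{A}(s)\mathbb{A}(t)^{-1}\|\ \geq1 .
\end{equation*}

\begin{lemma}\label{lemma:derivatives}
Given $r_0>0$ and $l\geq1$, there is $C$ with the following properties at every pair with $d(x,y)\geq r_0$. The covariant derivatives of order $l$ of $d$, of $\log\vartheta$ and of $(x,y,u)\mapsto c_{x,y}(u)$ are bounded by $CZ^C$. Moreover $Z\leq2Z(x,y)$ on the ball of radius $1/(CZ(x,y)^C)$ around $(x,y)$.
\end{lemma}

\begin{proof}
An orthogonal field with $Y''+\mathbb{K}Y=S$ and $Y(0)=Y(r)=0$ is given by
\begin{equation*}
Y(s)=-\int_s^r\mathbb{A}(s)\mathbb{A}(t)^{-1}\int_0^t\big(\mathbb{A}(t')\mathbb{A}(t)^{-1}\big)^\ast S(t')\,dt'\,dt ,
\end{equation*}
because for $Y=\mathbb{A}z$ the equation reads $(\mathbb{A}^\ast\mathbb{A}z')'=\mathbb{A}^\ast S$. Thus $|Y|\leq Z^4\sup|S|$. A tangential component simply solves $Y''=S$. Boundary values are removed by subtracting an affine function, and $Y'$ is estimated by interpolation between $Y$ and $Y''$. So any solution of the inhomogeneous Jacobi equation satisfies
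\begin{equation}\label{eq:Dirichlet}
|Y|+|Y'|\leq CZ^C\big(|Y(0)|+|Y(r)|+\sup|S|\big).
\end{equation}

Take normal coordinates at $x$ and at $y$. Let $Y$ be an iterated covariant derivative of order $l$ of $c=c_{x,y}$ with respect to these coordinates. Its boundary values are bounded. Differentiating $\nabla_u\partial_uc=0$ shows that $Y$ solves an inhomogeneous Jacobi equation. The right-hand side is a universal polynomial in the curvature tensor and its derivatives, in $\partial_uc$, and in the fields of order less than $l$ and their first $u$-derivatives. By \eqref{eq:Dirichlet} and induction, $Y$ and $\nabla_uY$ are $\bigO(Z^C)$. Further $u$-derivatives are read off from the equations. This proves the claim for $c$, and for $d=|\partial_uc|$.

For $\log\vartheta$, put $y_s=c_{x,y}(s/r)$ and differentiate
\begin{equation*}
\log\vartheta(x,y)=\log\vartheta(x,y_{r_0})+\int_{r_0}^r(\Delta_yd)(x,y_s)\,ds ,
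\end{equation*}
using $Z(x,y_s)\leq Z(x,y)$.

Finally, $Z-r$ is the supremum over $u,u'\in[0,1]$ of the norm of the differential of $y'\mapsto c_{x,y'}(u)$ at $y'=c_{x,y}(u')$. We apply the previous bounds when $d(x,y')\geq r_0/2$, and compactness of $M$ otherwise. They show that $Z$ is locally Lipschitz on $\{d\geq r_0/2\}$, with $|\nabla Z|\leq CZ^C$. The last claim follows.
\end{proof}

By lemma \ref{lemma:regular}(a), $Z\lessapprox1$ at regular pairs. So for some $C_1$ independent of $\eps$,
\begin{equation}\label{eq:tame}
\begin{gathered}
\text{all the derivatives in lemma \ref{lemma:derivatives} are $\lessapprox1$}\\
\text{within distance $\lambda^{-C_1\eps}$ of a $3$-regular pair with $d\geq r_0$.}
\end{gathered}
\end{equation}

\subsection{The parametrix}

By lemma \ref{lemma:old}, we may assume that $\hat g$ vanishes on $[-c_0/2,c_0/2]$. We must then show that $\tr(g(LD)Q(E))\to0$. Using complex conjugation, \eqref{eq:Garding} and a finite partition of unity, we may also assume
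\begin{equation*}
g(s)=\int\theta(u)e^{-ius}du,\qquad\theta\in C_c^\infty(\mathbb{R}),\quad\supp\theta\subset[K\eps,(K+2)\eps],
\end{equation*}
where $K$ is an integer with $c_0/4\leq K\eps\leq\kappa$.

Let $\psi(s)=\int\theta_1(t)e^{-its}dt$, where $\theta_1$ is smooth, has integral $1$, and is supported in a short interval of small positive times. By \cite[lemma 5.1.3]{Sog93}, the kernel of $\psi(D)$ is
\begin{equation*}
\lambda^{(n-1)/2}e^{i\lambda d}\vartheta^{-1/2}a^0+\bigO_{C^\infty}(\lambda^{-\infty}).
\end{equation*}
Here $a^0$ is bounded in $C^\infty$ and supported in $\{r_0\leq d\leq r_1\}$, where $r_0>0$, and $r_1\leq1$ is less than the injectivity radius. It is convenient to propagate with the differential operator
\begin{equation*}
H=\frac{-\Delta-\lambda^2}{2\lambda}=D+\frac{D^2}{2\lambda}.
\end{equation*}
Let $B_0=Q(E')$ and $B_1=\dots=B_K=Q(G')$, and let $b_0,\dots,b_K$ be the corresponding functions on $SM$. For $0\leq t\leq(K+2)\tau$ and $j=\min(K,\lfloor t/\tau\rfloor)$, set
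\begin{equation*}
W(t)=e^{-i(t-j\tau)H}B_je^{-i\tau H}B_{j-1}\cdots e^{-i\tau H}B_0\,\psi(D).
\end{equation*}
We claim that
\begin{equation}\label{eq:reduction}
\tr\big(g(LD)Q(E)\big)=\int\theta(u)\tr W(uL)\,du+o(1).
\end{equation}
Write $g(s)=g_0(s)e^{-iK\eps s}$ and $U=e^{-i\tau H}$. Where $LD$ is bounded, $\psi(D)\to1$ and $L(H-D)\to0$. Everywhere, $|H|\geq|D|/2$. So by \eqref{eq:count},
\begin{equation*}
\|g(LD)-\psi(D)g_0(LD)U^K\|_1\to0,\qquad\|g_0(LD)-g_0(LH)\|_1\to0 .
\end{equation*}
Next, $g_0(LD)$ commutes with $U$, so
\begin{equation*}
g_0(LD)\big(U^K-(B_1U)^K\big)=\sum_{j=0}^{K-1}U^j\,g_0(LD)(1-B_1)\,U(B_1U)^{K-1-j}.
\end{equation*}
This tends to $0$ in the norm $\|\cdot\|_1$, by \eqref{eq:discard} and \eqref{eq:full}, because $K$ is fixed. For the same reason $\|g(LD)(Q(E)-B_0)\|_1\to0$. Cyclicity of the trace now gives \eqref{eq:reduction}.

\begin{lemma}\label{lemma:parametrix}
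If $\eps$ is small enough, then uniformly in $t$, $x$ and $y$,
\begin{equation*}
(W(t)\delta_x)(y)=\lambda^{(n-1)/2}\sum_{\gamma\in\Gamma}\big(e^{i\lambda d}\vartheta^{-1/2}a(t)\big)(x,\gamma y)+\bigO(1).
\end{equation*}
The function $a(t)$ on $\widetilde{M}\times\widetilde{M}$ is supported on $2$-regular pairs with $t+r_0\leq d\leq t+1$, and $\nabla^la(t)\lessapprox\lambda^{l\delta}$ for each $l\geq0$.
\end{lemma}

\begin{proof}
Let $w=w(x,y)=\nabla_yd$ be the final vector of the segment from $x$ to $y$. Let $\mathcal{P}=\vartheta^{1/2}\Delta_y\vartheta^{-1/2}$. Since $\partial_r\log\vartheta=\Delta_yd$,
\begin{equation}\label{eq:transport}
(\partial_t+iH)\big(e^{i\lambda d}\vartheta^{-1/2}a\big)=e^{i\lambda d}\vartheta^{-1/2}\Big(\partial_t+\partial_r-\frac{i}{2\lambda}\mathcal{P}\Big)a .
\end{equation}

The operators $B_j$ lift to $\widetilde{M}$. In a chart, the left quantization of a symbol $b$ sends $e^{i\lambda\phi}u$ to
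\begin{equation*}
e^{i\lambda\phi(y)}\Big(\frac{\lambda}{2\pi}\Big)^n\iint e^{i\lambda(y-z)\cdot\xi}\,b\big(y,\xi+\Xi(y,z)\big)u(z)\,dz\,d\xi ,
\end{equation*}
where $\Xi(y,z)=\int_0^1\phi'(z+s(y-z))\,ds$. We use this with $\phi=d(x,\cdot)$ and $u=\vartheta^{-1/2}a$, where $a$ is supported on regular pairs, or on pairs at bounded distance. Cut $a$ into pieces of diameter $\lambda^{-2C_1\eps}$. By \eqref{eq:tame}, we can modify $\phi$ away from each piece so that its derivatives are $\lessapprox1$ in the whole chart. Stationary phase for the fixed quadratic phase $(y-z)\cdot\xi$ then gives
\begin{equation}\label{eq:jump}
B_j\big(e^{i\lambda d}\vartheta^{-1/2}a\big)\sim e^{i\lambda d}\vartheta^{-1/2}\Big(b_j(w)a+\sum_{p\geq1}\lambda^{-p}\mathcal{L}_{j,p}a\Big).
\end{equation}
The $\mathcal{L}_{j,p}$ are differential operators in $y$. They do not depend on the cutting or on the modifications. Each term of $\mathcal{L}_{j,p}a$ is the product of a derivative of $a$ and a derivative of the symbol of $B_j$ at $w$, of total order at most $2p$, with a polynomial in the derivatives of $d$ and $\log\vartheta$. The remainder after the terms $p<p_0$ is bounded by $\lambda^{-p_0}$ times $2p_0+2n+1$ derivatives of the amplitude in the integral.

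We solve \eqref{eq:transport} between the times $j\tau$, and \eqref{eq:jump} at these times, in powers of $1/\lambda$. For $s\leq t$, let $y^{t-s}$ be the base point of $\varphi_{s-t}w$, and set
\begin{equation*}
\big(\mathcal{S}(t,s)a\big)(x,y)=a(x,y^{t-s})\prod_{j\leq K,\ s<j\tau\leq t}b_j(\varphi_{j\tau-t}w)
\end{equation*}
if $d(x,y)>t-s$, and $0$ otherwise. The solution is $a_0(t)=\mathcal{S}(t,0)(b_0a^0)$ and, for $k\geq1$,
\begin{equation*}
a_k(t)=\frac i2\int_0^t\mathcal{S}(t,s)\mathcal{P}a_{k-1}(s)\,ds+\sum_{j\leq K,\ j\tau\leq t}\ \sum_{p=1}^k\mathcal{S}(t,j\tau)\mathcal{L}_{j,p}\,a_{k-p}(j\tau^-).
\end{equation*}
Here $a_0(0^-)=a^0$, and $a_k(0^-)=0$ for $k\geq1$.

On the support of $a_k(t)$ we have $t+r_0\leq d\leq t+1$, and $\varphi_{j\tau-t}w\in\supp b_j$ whenever $j\leq K$ and $j\tau\leq t$. These vectors are within $\lambda^{-\delta}$ of $G'$, and the first one is within $\lambda^{-\delta}$ of $E'$. Every point of the segment is within time $3\tau$ of one of them. For small $\eps$, the pair is therefore $2$-regular by \eqref{eq:stable}.

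In estimating $a_k$ we must not lose a factor $\lambda^{C\eps}$ in each block, since $K$ is of order $1/\eps$. By \eqref{eq:tame}, the derivatives of $y^{t-s}$ and $\varphi_{j\tau-t}w$ with respect to $(x,y)$ are $\lessapprox1$, however many blocks are crossed. Also $0\leq b_j\leq1$, and a derivative of order $l$ affects at most $l$ of the factors $b_j$. So $\mathcal{S}(t,s)$ preserves a family of bounds $\nabla^la\lessapprox\lambda^{(l+2k)\delta}$, $l\geq0$, with exponents independent of $K$. Induction on $k$ gives
\begin{equation*}
\nabla^la_k(t)\lessapprox\lambda^{(l+2k)\delta}.
\end{equation*}

Put $a=\sum_{k\leq k_0}\lambda^{-k}a_k$. The errors in \eqref{eq:transport} and \eqref{eq:jump} are supported in $\{d\leq2\kappa L\}$, so the sums over $\Gamma$ have $\bigO(\lambda^C)$ terms. Moreover $\vartheta^{-1}$ is bounded, by \eqref{eq:Bon}. Hence the errors on $M$ and their first $n$ derivatives in $y$ are $\lessapprox\lambda^{C-(1-2\delta)k_0}$, with $C$ independent of $k_0$ and $\eps$. We choose $k_0$ large and then $\eps$ small, so that they are $\bigO(\lambda^{-n-1})$. On the semiclassical Sobolev space of order $n$, the group $e^{-itH}$ is unitary and the $B_j$ are uniformly bounded. By Duhamel's formula the total error is $\bigO(\lambda^{-n})$ in that space, and so it is $\bigO(1)$ pointwise.
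\end{proof}

\subsection{End of the proof}

On the diagonal, the phases in lemma \ref{lemma:parametrix} are the displacement functions $d_\gamma(x)=d(x,\gamma x)$. Near their critical points, each positive exponent gives one direction of convexity.

\begin{lemma}\label{lemma:Hessian}
Let $\eps$ be small enough. Assume that $(x,\gamma x)$ is $2$-regular, that $r=d_\gamma(x)\geq c_0L/4$, and that $|\nabla d_\gamma(x)|\leq\lambda^{-1/4}$. Then $\Hess d_\gamma(x)\geq\lambda^{-C\eps}$ on a subspace of dimension $m$, with $C$ independent of $\eps$.
\end{lemma}

\begin{proof}
The segment projects to a geodesic loop in $M$, with initial vector $v$ and final vector $w$, and $\nabla d_\gamma=w-v$. We identify $v^\perp$ with $w^\perp$ by the small rotation taking $v$ to $w$.

Let $T=c_1L$. We choose $c_1\leq c_0/4$, depending only on $M$, so small that for $0\leq u\leq T$ and $|\xi|=1$,
\begin{equation}\label{eq:shadow}
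d(\varphi_uw,\varphi_uv)\leq\lambda^{-1/8},\qquad|\Phi_u(w)\xi|\leq|\Phi_u(v)\xi|+\lambda^{-1/8}.
\end{equation}
By \eqref{eq:stable}, the extension of our segment to $[0,r+T]$ is $3$-regular. In the rest of this proof, $\simeq$ denotes equality up to $\bigO(\lambda^{-c})$, where $c=\frac12\min(\sigma c_1,1/8)$.

Take a unit vector $\xi=(J(0),J'(0))$ in the space $\mathcal{F}$ of lemma \ref{lemma:regular}(c). Then $J(r)\simeq0$ and $J'(r)\simeq0$. Put $X=J(0)$ and $\mathbb{U}=\mathbb{U}(r)$. On Jacobi fields, the index form is the symmetric form $I(J_1,J_2)=\langle J_1',J_2\rangle|_0^r$. By the second variation formula,
\begin{equation*}
\Hess d_\gamma(X,X)=I(J+J_1,J+J_1),
\end{equation*}
where $J_1$ is a Jacobi field with $J_1(0)=0$ and $J_1(r)\simeq X$. We have $I(J,J)\simeq-\langle J'(0),X\rangle$, $I(J,J_1)\simeq0$ and $I(J_1,J_1)\simeq\langle\mathbb{U}X,X\rangle$. Thus
\begin{equation*}
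\Hess d_\gamma(X,X)\simeq\langle\mathbb{U}X-J'(0),X\rangle .
\end{equation*}

Let $\mathbb{V}_T$ be the matrix $\mathbb{D}_T'(0)$ of the vector $w$. By \eqref{eq:shadow}, $\Phi_T(w)\xi\simeq0$. So \eqref{eq:two-point} and \eqref{eq:Bon} give $J'(0)\simeq\mathbb{V}_TX$. The symmetric matrix $\mathbb{U}-\mathbb{V}_T$ is bounded. It is also non-negative: it represents the index form on the Jacobi fields broken at time $r$ and vanishing at $0$ and $r+T$, and there are no conjugate points. Therefore $\mathbb{U}-\mathbb{V}_T\geq C^{-1}(\mathbb{U}-\mathbb{V}_T)^2$, and
\begin{equation}\label{eq:nu}
\Hess d_\gamma(X,X)\geq C^{-1}\nu^2-C\lambda^{-c},\qquad\nu:=|\mathbb{U}X-J'(0)| .
\end{equation}

It remains to bound $\nu$ from below. The vector $\xi'=(X,\mathbb{U}X)$ is at distance $\nu$ from $\xi$. It is the Cauchy datum at time $r$ of a Jacobi field vanishing at time $0$. We apply lemma \ref{lemma:regular}(a) on the extended segment, and then \eqref{eq:shadow} and lemma \ref{lemma:regular}(c). For $0\leq u\leq T$, this gives
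\begin{equation*}
1-\nu\leq|\xi'|\leq\lambda^{C\eps}|\Phi_u(w)\xi'|\leq\lambda^{C_2\eps}\big(e^{-\sigma u}+\lambda^{-1/8}+e^{Cu}\nu\big).
\end{equation*}
For small $\eps$ we may take $u=(C_2+1)\eps L/\sigma$, and we find $\nu\geq\lambda^{-C\eps}$. Since $c$ does not depend on $\eps$, \eqref{eq:nu} yields $\Hess d_\gamma(X,X)\geq\lambda^{-C\eps}$. In particular $\xi\mapsto X$ is injective on $\mathcal{F}$. As $|X|\leq1$, its image is the required subspace.
\end{proof}

We can now estimate $\Tr W(t)$ for $K\tau\leq t\leq(K+2)\tau$. By \eqref{eq:E}, we may fix $\alpha\in(0,1/4)$, independent of $\eps$, such that
\begin{equation}\label{eq:alpha}
\frac{n-1-m+\kappa\chi_0}{2}+n\alpha<n-1 .
\end{equation}
Let $\ell=\lambda^{-C_3\eps}$, where $C_3$ is large and independent of $\eps$. Take a partition of unity on $M$ made of $\bigO(\ell^{-n})\lessapprox1$ functions, each supported in a ball of radius $\ell$ and with derivatives $\lessapprox1$. Let $\zeta$ be one of them, lifted to a ball $B(x_1,\ell)\subset\widetilde{M}$. By lemma \ref{lemma:parametrix}, we have to sum the integrals
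\begin{equation*}
I_\gamma=\int e^{i\lambda d_\gamma(x)}\zeta(x)\big(\vartheta^{-1/2}a(t)\big)(x,\gamma x)\,dx .
\end{equation*}
We only keep those $\gamma$ for which the integrand is not identically zero. Then $(x_1,\gamma x_1)$ is within $2\ell$ of a $2$-regular pair. If $C_3$ is large, \eqref{eq:tame} applies within distance $10\ell$ of $(x_1,\gamma x_1)$, and there $\vartheta$ is comparable to $\vartheta_\gamma:=\vartheta(x_1,\gamma x_1)$.

We split $I_\gamma$ with the cutoff $\beta(\lambda^{1-2\alpha}|\nabla d_\gamma|^2)$. On the support of $1-\beta$ we have $|\nabla d_\gamma|\geq C^{-1}\lambda^{\alpha-1/2}$, and we integrate by parts along $\nabla d_\gamma/(i\lambda|\nabla d_\gamma|^2)$. Up to factors $\lessapprox1$, each derivative costs at most $\lambda^{1/2-\alpha}$, because $\delta<1/4$. Each integration thus gains $\lambda^{-2\alpha}$. After $\lceil n/\alpha\rceil$ of them, this part is $\lessapprox\lambda^{-n}\vartheta_\gamma^{-1/2}$.

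If the other integrand is non-zero at some point $x$, then lemma \ref{lemma:Hessian} applies at $x$. In normal coordinates at $x$, the third derivatives of $d_\gamma$ are $\lessapprox1$, with an exponent independent of $C_3$. So for large $C_3$, the bound $\partial^2d_\gamma\geq\frac12\lambda^{-C\eps}$ holds on a fixed $m$-plane throughout $B(x,2\ell)$. In this ball, each parallel $m$-plane meets $\{|\nabla d_\gamma|\leq\lambda^{\alpha-1/2}\}$ in a set of diameter $\lessapprox\lambda^{\alpha-1/2}$. By Fubini's theorem, we obtain altogether
\begin{equation}\label{eq:one-term}
I_\gamma\lessapprox\lambda^{-m/2+n\alpha}\,\vartheta_\gamma^{-1/2}.
\end{equation}

The balls $B(\gamma x_1,\ell)$ are disjoint and contained in $B(x_1,2\kappa L)$. Using polar coordinates around $x_1$, we get
\begin{equation*}
\ell^n\sum_\gamma\vartheta_\gamma^{-1}\leq C\int_{B(x_1,2\kappa L)}\frac{dy}{\vartheta(x_1,y)}=2C\kappa L\vol(\mathbb{S}^{n-1}).
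\end{equation*}
Our segments have length at most $(\kappa+3\eps)L$, so $\vartheta_\gamma\lessapprox\lambda^{\kappa\chi_0}$ by lemma \ref{lemma:regular}(b). Hence
\begin{equation*}
\sum_\gamma\vartheta_\gamma^{-1/2}\leq\Big(\max_\gamma\vartheta_\gamma^{1/2}\Big)\sum_\gamma\vartheta_\gamma^{-1}\lessapprox\lambda^{\kappa\chi_0/2}.
\end{equation*}
Together with \eqref{eq:one-term}, and after summing over the partition of unity, this gives
\begin{equation*}
\Tr W(t)\lessapprox\lambda^{(n-1-m+\kappa\chi_0)/2+n\alpha}.
\end{equation*}
By \eqref{eq:alpha}, we can finally choose $\eps$ so small that $\Tr W(t)=\bigO(\lambda^{n-1-c'})$ for some $c'>0$, uniformly in $t$. The right-hand side of \eqref{eq:reduction} then tends to $0$. This proves lemma \ref{lemma:new}, and with it theorems \ref{thm:new} and \ref{thm:curv}. \qed

\end{document}
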